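\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathscr L}
\newcommand{\EE}{\mathscr E}
\newcommand{\II}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\Tail}{\operatorname{Tail}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Optimal continuity for Stefan problems]{The optimal modulus of continuity\\ for nonlocal and local Stefan problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $\partial_te+\LL\phi(e)=0$, where $\LL$ is a fractional $p$-Laplacian with a measurable kernel and $p>1$. The temperature $\phi(e)$ of a bounded weak solution is shown to be continuous for every continuous nondecreasing $\phi$, and Dini continuous if $\phi$ is Lipschitz. For the two-phase Stefan problem with $sp<N$ we obtain the modulus $|\log r|^{-\sigma}$, where $\sigma=\max\{1,\frac{N(p-1)}{N-sp}\}$, and we show that this exponent is optimal. We also prove the optimal modulus $|\log r|^{-2/(N-2)}$ for the classical two-phase problem in dimensions $N\ge3$.

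\smallskip
\noindent\textbf{Mathematics Subject Classification (2020):} 35R11, 35B65, 35K65, 80A22

\noindent\textbf{Key Words:} Stefan problem, fractional $p$-Laplacian, modulus of continuity, intrinsic scaling
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the continuity of the temperature $u$ in the equation
\begin{equation}\label{eq}
\partial_te+\LL u=0,\qquad u=\phi(e)\qquad\text{in }E_T=E\times(0,T].
\end{equation}
Here $E\subset\R^N$ is open, $e$ is the enthalpy, $\phi:\R\to\R$ is continuous and nondecreasing, and
\[
\LL u(x,t)=\mathrm{P.V.}\int_{\R^N}K(x,y,t)\,J\big(u(x,t)-u(y,t)\big)\,dy,\qquad J(a)=|a|^{p-2}a,
\]
with $p>1$. The kernel is measurable and, for some $s\in(0,1)$ and $C_o,C_1>0$,
\begin{equation}\label{K}
C_o|x-y|^{-N-sp}\le K(x,y,t)=K(y,x,t)\le C_1|x-y|^{-N-sp}.
\end{equation}
The choice $\phi(e)=e$ gives the parabolic fractional $p$-Laplacian. The two-phase Stefan problem with latent heat $L\ge0$ corresponds to
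\[
\phi_L(e)=(e-L)_+-e_-,\qquad a_\pm=\max\{\pm a,0\}.
\]

We call $\{N,s,p,C_o,C_1\}$ the \emph{data}. The letters $\gamma$ and $c$ denote large and small positive constants that depend only on the data, unless stated otherwise. Weak solutions, cylinders and tails are defined in Section~\ref{S:def}. A cylinder $Q=Q_R(\omega^{2-p})$ with closure in $E_T$ is a \emph{reference cylinder} if
\[
2\sup_Q|u|+\Tail(u;Q)\le\omega .
\]
Every point of $E_T$ is the vertex of one, with $R$ and $\omega$ uniform on compact sets.

\begin{theorem}\label{T1}
Let $p>1$, let $\phi$ be continuous and nondecreasing, and let $(e,u)$ be a locally bounded weak solution of \eqref{eq}--\eqref{K}. Then $u$ is continuous in $E_T$. If $\phi$ is $1$-Lipschitz, then for every reference cylinder $Q=Q_R(\omega^{2-p})$,
\begin{equation}\label{dini}
\int_0^R\osc_{Q_r(\omega^{2-p})}u\;\frac{dr}r\le\gamma\Big(\omega+\osc_Qe\Big).
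\end{equation}
\end{theorem}

For the Stefan problem we determine the exact rate. When $sp<N$, put
\[
\lambda=N(p-2)+sp,\qquad
\sigma=\max\Big\{1,\frac{N(p-1)}{N-sp}\Big\}=1+\frac{\lambda_+}{N-sp}.
\]

\begin{theorem}\label{T2}
Let $p>1$, $sp<N$ and $\phi=\phi_L$. There is $\alpha>0$, depending only on the data, such that for every locally bounded weak solution and every reference cylinder $Q_R(\omega^{2-p})$,
\begin{equation}\label{mod}
\osc_{Q_r(\omega^{2-p})}u\le\gamma\omega\Big(\frac rR\Big)^{\alpha}+\gamma L\Big(\log\frac{2R}r\Big)^{-\sigma}\qquad\text{for }0<r<R.
\end{equation}
\end{theorem}

\begin{theorem}\label{T3}
Let $p>1$, $sp<N$, $K=|x-y|^{-N-sp}$ and $\phi=\phi_1$. For every small $r>0$ there is a weak solution in $B_2\times(-2,0]$, with $0\le u\le1$ in $\R^N\times(-2,0]$, such that
\[
\osc_{Q_r}u\ge c\,|\log r|^{-\sigma}.
\]
If $\lambda=0$, the right-hand side is to be divided by $(\log|\log r|)^{N/(N-sp)}$.
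\end{theorem}

Part of the argument also applies to the classical problem
\begin{equation}\label{loc}
\partial_te-\operatorname{div}\big(A(x,t)Du\big)=0,\qquad u=\phi_L(e),
\end{equation}
where $A$ is measurable, $A\xi\cdot\xi\ge C_o|\xi|^2$ and $|A|\le C_1$.

\begin{theorem}\label{T4}
Let $N\ge3$ and let $(e,u)$ be a weak solution of \eqref{loc} in $B_R\times(-R^2,0)$ with $\osc u\le\omega$. Then, with $\gamma,\alpha>0$ depending only on $N,C_o,C_1$,
\[
\osc_{B_r\times(-r^2,0)}u\le\gamma\omega\Big(\frac rR\Big)^{\alpha}+\gamma L\Big(\log\frac{2R}r\Big)^{-\frac2{N-2}}\qquad\text{for }0<r<R.
\]
\end{theorem}

\begin{remark}\upshape
The exponent in Theorem~\ref{T4} is optimal. Herrero and Vel\'azquez \cite{HV} constructed one-phase solutions in which a ball of ice has radius $\rho(t)\approx|t|^{1/2}|\log|t||^{-1/(N-2)}$ as $t\uparrow0$. Testing \eqref{loc} with a smooth cutoff in $B_{2\rho(t)}$ shows that the supremum of $u$ over $B_{2\rho(t)}\times(t,0)$ is at least $c\rho(t)^2/|t|\approx|\log|t||^{-2/(N-2)}$. In particular, the local analogue of \eqref{dini} is false for $N\ge4$.
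\end{remark}

\begin{remark}\upshape
Theorem~\ref{T3} shows that the estimate \eqref{mod} is optimal; the solution in it depends on $r$. We do not determine the optimal modulus for $sp\ge N$. Nor do we know whether the exponent $\sigma$ is valid for all Lipschitz $\phi$ when $\sigma>1$.
\end{remark}

\subsection{Novelty and Significance}
For $\phi(e)=e$, H\"older continuity is due to Liao \cite{Liao} and to Adimurthi, Prasad and Tewary \cite{APT}. Harnack and gradient estimates have followed \cite{Prasad,GJS}, as have results for power nonlinearities; see \cite{mixed} and its references. These equations are invariant under scaling, while the latent heat becomes dominant as the oscillation decreases.

For the nonlocal Stefan problem with $p=2$, continuity was proved by Athanasopoulos and Caffarelli \cite{AC}, and for general kernels together with Milakis \cite{ACM}. See also \cite{dPQR} for filtration equations and \cite{dTEV} for qualitative properties. The closest earlier work is by Kim, Lee and Prasad \cite{KLP}, who obtained a modulus $|\log r|^{-\varsigma}$, with a small exponent $\varsigma$, in the degenerate range. To our knowledge, neither continuity for arbitrary $\phi$ nor the optimal exponent was known, even for the fractional Laplacian. In that case $\sigma=N/(N-2s)$.

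For the classical problem, continuity goes back to \cite{CE,DB}, and more general enthalpies are studied in \cite{DV,GL}. In the one-phase case with the Laplacian, Caffarelli and Friedman \cite{CF} reached every exponent below $2/(N-2)$. The best two-phase exponents known to us are $2/(N+2)$ in \cite{BKU} and $2/N$ in \cite{Liao2}.

The nonlocal exponent does not tend to the local one as $s\to1$. To see why, let $p=2$ and consider a ball of ice that shrinks through $n$ dyadic scales in water of temperature $1$. Suppose that it spends a time $\Theta r^{2s}$ at radius $r$. At each scale it cools the water by $\Theta^{-(N-2s)/(2s)}$, which forces $\Theta\gtrsim n^{2s/(N-2s)}$. In the local problem, heat is absorbed only at the surface of the ice, and a latent heat $L\approx\Theta$ suffices. In the nonlocal problem, the core of the ice absorbs $\Theta$ units of enthalpy at every scale, so $L\gtrsim n\Theta$.

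Accordingly, we reduce the oscillation of the \emph{enthalpy}. The main tool is Lemma~\ref{heat}, a DeGiorgi iteration on the level sets of $e$. It uses no Sobolev inequality, so flat parts of $\phi$ do not affect it. A second tool, Lemma~\ref{transfer}, measures the effect of the ice by its capacity instead of its volume.

Several ingredients come from earlier work. The organization of the intrinsic scaling and of the tail estimates follows \cite{Liao}. The gain from long jumps is the one exploited in \cite{CCV,Cozzi}, and time-dependent levels appear in \cite{Sil,KW}. Proposition~\ref{entropy} is a nonlocal form of Carrillo's entropy inequality \cite{Car}. The test functions in Proposition~\ref{flux} and Section~\ref{S:ex} are those of the theory of measure data \cite{BG,KM}.

\subsection{Definitions and Notations}\label{S:def}
\subsubsection{Notion of Weak Solution}
Write $\delta g=g(x,t)-g(y,t)$ and
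\[
\EE(u,g)=\frac12\iint_{\R^N\times\R^N}K\,J(\delta u)\,\delta g\,dx\,dy .
\]
A \emph{locally bounded weak solution} is a pair $e\in L^\infty_{\rm loc}(E_T)$, $u\in L^p_{\rm loc}(0,T;W^{s,p}_{\rm loc}(E))$, with $u=\phi(e)$ a.e.\ in $E_T$, such that
\[
t\mapsto\int_{\R^N}\frac{|u(x,t)|^{p-1}}{1+|x|^{N+sp}}\,dx
\]
is locally bounded in $(0,T]$, and
\[
\iint e\,\partial_t\zeta\,dx\,dt=\int\EE(u,\zeta)\,dt
\]
for every test function $\zeta$. By a test function we mean a Lipschitz function with compact support in $E\times(0,T)$. For \eqref{loc} we replace $W^{s,p}$ by $W^{1,2}$, put $\EE(u,g)=\int ADu\cdot Dg\,dx$, and drop the condition at infinity. Solutions are not assumed to be limits of regularized ones.

\subsubsection{Some Notations}
Suprema, infima and oscillations are essential ones. Placing the vertex at the origin, we write $Q_r(\theta)=B_r\times(-\theta r^{sp},0)$, $Q_r=Q_r(1)$, and
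\[
\Tail\big(g;Q_r(\theta)\big)^{p-1}=\sup_{-\theta r^{sp}<t<0}r^{sp}\int_{|y|>r}\frac{|g(y,t)|^{p-1}}{|y|^{N+sp}}\,dy .
\]
The Gagliardo seminorm of $W^{s,p}(B)$ is $[\,\cdot\,]_B$. For constants $a,b$, the pair
\[
\pm\omega^{-1}(e-a,\,u-b)\big(\rho x,\ \omega^{2-p}\rho^{sp}t\big)
\]
solves an equation of the same type with the same data. This \emph{rescaling} preserves the Lipschitz constant of $\phi$ and turns the latent heat $L$ into $L/\omega$.

\section{Energy Estimates}

Let $\psi$ be monotone and Lipschitz, and let $\Psi'=\psi\circ\phi$. In Appendix~\ref{A} we verify the chain rule
\begin{equation}\label{chain}
\iint\Psi(e)\,\partial_t\zeta\,dx\,dt=\int\EE\big(u,\psi(u)\zeta\big)\,dt .
\end{equation}
It does not distinguish the levels of $e$ inside a flat part of $\phi$. The next result does.

\begin{proposition}\label{entropy}
Suppose $|\{e=\kappa\}|=0$, which excludes only countably many $\kappa$. For every test function $\zeta\ge0$,
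\[
-\iint(\kappa-e)_+\partial_t\zeta\,dx\,dt\le\int\EE\big(u,\one_{\{e<\kappa\}}\zeta\big)\,dt,
\]
and the last integral converges absolutely.
\end{proposition}

\begin{proof}
Let $\theta=\phi(\kappa)$ and abbreviate $\langle g\rangle=\int\EE(u,g)\,dt$. The claim is local, so we may change $\phi$ outside a large interval and assume that $\phi^{-1}(\theta)=[\kappa_1,\kappa_2]$ is bounded. For any function $\psi$,
\begin{equation}\label{split}
\delta(\psi\zeta)=\min\{\zeta(x,t),\zeta(y,t)\}\,\delta\psi+\tilde\psi\,\delta\zeta,
\end{equation}
where $\tilde\psi$ is the value of $\psi$ at the point where $\zeta$ is larger. Use \eqref{chain} with $\psi(u)=\min\{1,(u-\theta)_\mp/\eps\}$ and let $\eps\downarrow0$. The first term of \eqref{split} contributes with a fixed sign. The second is dominated by the integrable function $K|\delta u|^{p-1}|\delta\zeta|$. By Fatou's lemma, the integrals in
\[
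\mu_-(\zeta)=\langle\one_{\{u<\theta\}}\zeta\rangle+\iint(\kappa_1-e)_+\partial_t\zeta,\qquad
\mu_+(\zeta)=\iint(e-\kappa_2)_+\partial_t\zeta-\langle\one_{\{u>\theta\}}\zeta\rangle
\]
converge absolutely, and $\mu_\pm$ are nonnegative Radon measures.

Consequently $\langle\one_{\{u=\theta\}}\zeta\rangle$ converges absolutely too. Its integrand vanishes unless exactly one of $u(x,t)$, $u(y,t)$ equals $\theta$. Hence
\[
g=\one_{\{u=\theta\}}\int_{\R^N}KJ(\delta u)\,dy
\]
is locally integrable, and $\langle\one_S\zeta\rangle=\iint_Sg\zeta$ for every measurable $S\subset\{u=\theta\}$.

Let $\bar e=e+(\kappa_1-e)_+-(e-\kappa_2)_+$ be the projection of $e$ onto $[\kappa_1,\kappa_2]$. The equation and the definition of $\mu_\pm$ give $\partial_t\bar e=-g-\mu_-+\mu_+$. Mollifying in $(x,t)$, we get
\[
\partial_t(\kappa-\bar e_\eps)_+\le\one_{\{\bar e_\eps<\kappa\}}g_\eps+(\mu_-)_\eps .
\]
Almost everywhere on $\{g\ne0\}$ we have $\bar e=e\ne\kappa$. Letting $\eps\downarrow0$ therefore yields
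\[
-\iint(\kappa-\bar e)_+\partial_t\zeta\le\langle\one_{\{u=\theta,\,e<\kappa\}}\zeta\rangle+\mu_-(\zeta).
\]
To conclude, insert the definition of $\mu_-$ and use $(\kappa-e)_+=(\kappa-\bar e)_++(\kappa_1-e)_+$.
\end{proof}

\begin{corollary}\label{super}
Let $\nu$ be a compactly supported finite measure on $\R$ without atoms. Let $w(\kappa,t)\ge0$ be bounded, Borel, and Lipschitz in $t$ uniformly in $\kappa$. Put
\[
\psi(a,t)=\int_a^\infty w(\kappa,t)\,d\nu(\kappa),\qquad\Phi(a,t)=\int_a^\infty\psi(b,t)\,db .
\]
For every Lipschitz $\eta\ge0$ with compact support in $E$, in the sense of distributions,
\[
\frac d{dt}\int\Phi(e,t)\eta^p\,dx\le\int(\partial_t\Phi)(e,t)\eta^p\,dx+\EE\big(u,\psi(e,t)\eta^p\big).
\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{entropy} with $\zeta=\eta^p(x)\xi(t)w(\kappa,t)$, where $\xi\ge0$, and integrate against $d\nu(\kappa)$. By \eqref{split}, the positive part of the integrand is at most a multiple of $K|\delta u|^{p-1}|\delta\eta|$. So the integrations may be exchanged.
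\end{proof}

The second estimate applies on a range of temperatures that carries no latent heat. We write $u_k=\min\{u,k\}$.

\begin{proposition}\label{flux}
Let $sp<N$, $k\ge1$ and $\eps\in(0,1)$. Suppose that $\phi(a)=a$ on $[0,k]$, that $e\ge0$ in $B_4\times(-1,0)$, and that $\int_{|y|>4}u_-^{p-1}|y|^{-N-sp}dy\le1$ for $-1<t<0$. Then, for a.e.\ $t_*\in(-1,0)$ and all $1\le r<r'\le3$,
\begin{multline}\label{E}
\sup_{-1<t<t_*}\int_{B_r}u_k\,dx+k^{p-1}\int_{-1}^{t_*}\big|\{u(\cdot,t)\ge k\}\cap B_r\big|^{1-\frac{sp}N}dt\\
\le\gamma\int_{B_{r'}}u_k(\cdot,t_*)\,dx+\frac\gamma{(r'-r)^p}\int_{-1}^{t_*}\!\int_{B_{r'}}(1+u_k)^{(1+\eps)(p-1)}dx\,dt,
\end{multline}
where $\gamma$ depends on the data and $\eps$.
\end{proposition}

\begin{proof}
Take $\psi(a)=(1-a/k)_+\big(1+(1+a)^{-\eps}\big)$ for $a\ge0$. Then $\psi\le2$ and
\[
-\psi'(a)\ge c\big(k^{-1}+(1+a)^{-1-\eps}\big)\quad\text{on }(0,k).
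\]
The primitive $\Psi$ with $\Psi(0)=0$ satisfies $\frac12u_k\le\Psi(e)\le2u_k$. Let $\eta$ be a cutoff in $B_{r'}$ with $\eta=1$ on $B_r$ and $|D\eta|\le2/(r'-r)$. By \eqref{chain},
\[
\frac d{dt}\int\Psi(e)\eta^p\,dx=-\EE(u,\psi(u)\eta^p).
\]

Consider $x,y\in B_4$ with $u(x)\le u(y)$, and put $\Xi=-J(\delta u)\,\delta(\psi(u)\eta^p)$. If $u(y)\ge k$ or $\eta(x)\ge\eta(y)$, then $\Xi\ge k^{-1}|\delta u_k|^p\eta^p(x)$. Otherwise $y\in B_{r'}$, and Young's inequality gives
\begin{align*}
\Xi&\ge|\delta u|^{p-1}\big(|\delta\psi(u)|\,\eta^p(y)-2p\,\eta^{p-1}(y)|\delta\eta|\big)\\
&\ge ck^{-1}|\delta u_k|^p\eta^p(y)-\gamma(1+u_k(y))^{(1+\eps)(p-1)}|\delta\eta|^p .
\end{align*}
For $y\notin B_4$ we have $J(\delta u)\psi(u(x))\le2(u_k(x)+u_-(y))^{p-1}$. Integrating in time, we find that
\[
\sup_{t<t_*}\int_{B_r}u_k\,dx+k^{-1}\int_{-1}^{t_*}[u_k]_{B_r}^p\,dt
\]
is bounded by the right-hand side of \eqref{E}. Finally, the Sobolev inequality \cite[Theorem 6.7]{DPV} gives
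\[
k^p|\{u\ge k\}\cap B_r|^{1-\frac{sp}N}\le\gamma[u_k]^p_{B_r}+\gamma k\int_{B_r}u_k^{p-1}dx.\qedhere
\]
\end{proof}

\section{Preliminary Tools}

The first lemma says that heat present in a ball raises the enthalpy at almost every point of a smaller ball. Its constant does not depend on $\phi$.

\begin{lemma}\label{heat}
There is $\gamma_*>1$, depending only on the data, with the following property. Let $(e,u)$ be a solution in $B_{2\rho}\times I$, where $I=(t_o,t_2)$, with $e$ bounded and $e\ge e_o$. Put $v=u-\phi(e_o)$. Let $m,h>0$ satisfy $\phi(e_o+4m)-\phi(e_o)\le h$ and
\begin{equation}\label{H1}
|I|\Big(\frac{h^{p-1}}{\rho^{sp}}+\sup_{t\in I}\int_{|y|>2\rho}\frac{v_-^{p-1}}{|y|^{N+sp}}\,dy\Big)\le\frac m{\gamma_*}.
\end{equation}
If $t_1\in I$ and
\begin{equation}\label{H2}
\rho^{-N-sp}\int_{t_o}^{t_1}\!\int_{B_{2\rho}}v^{p-1}dx\,dt\ge\gamma_*m,
\end{equation}
then $e\ge e_o+m$ a.e.\ in $B_\rho\times(t_1,t_2)$.

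If instead of \eqref{H2} we have $(e_o+4m-e(\cdot,t))_+\to0$ in $L^1(B_{2\rho})$ as $t\downarrow t_o$, then $e\ge e_o+m$ a.e.\ in $B_\rho\times I$.
\end{lemma}

\begin{proof}
Rescale so that $\rho=m=1$ and $e_o=\phi(e_o)=0$. Let $P$ be the quantity in parentheses in \eqref{H1}, so that $|I|P\le1/\gamma_*$. Put
\[
g(t)=C_o4^{-N-sp}\int_{B_2}(u-h)_+^{p-1}dy .
\]
For large $\gamma_*$, \eqref{H1} and \eqref{H2} give $\int_{t_o}^{t_1}g\,dt\ge8$. With a constant $\gamma_1$ to be fixed in terms of the data, define
\[
k(t)=\min\Big\{4,\frac12\int_{t_o}^tg\,d\tau\Big\}-2\gamma_1P(t-t_o).
\]
Under the alternative hypothesis, replace the minimum by $4$. In both cases $k$ is Lipschitz and $k'\le\frac12g-2\gamma_1P$. If $\gamma_*\ge2\gamma_1$, then $k\ge3$ on the time interval in the conclusion. For $n\ge0$ set
\[
k_n=k-2+2^{-n},\quad r_n=1+2^{-n},\quad A_n(t)=\{e(\cdot,t)<k_n(t)\}\cap B_{r_n},\quad M_n=\sup_I|A_n(t)| .
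\]
Let $\beta=\min\{1,(1-s)p/N\}$, and fix $b\ge2^{N+p+1}$ with $b^\beta\ge2^{p+3}$. We prove by induction that $M_n\le|B_2|b^{-n}$. This implies the lemma. It is clear for $n=0$, and we assume it for all indices up to $n$.

Let $\eta$ be a cutoff with $\eta=1$ on $B_{r_{n+1}}$, $\eta=0$ for $|x|\ge1+\frac342^{-n}$, and $|D\eta|\le2^{n+2}$. We apply Corollary~\ref{super} to
\[
\psi(a,t)=(k_n(t)-a)_+^2\big(2-\phi(a)/h\big),\qquad a\ge0,
\]
which has the required form with $d\nu=da+d\phi$ on $[0,4]$. Put $z=(k_n-e)_+\le4$. Evaluated at $a=e$, we have
\[
z^2\le\psi\le2z^2,\qquad\Phi\ge\tfrac13z^3,\qquad\partial_t\Phi=k'Z\quad\text{with }z^2\le Z\le2z^2 .
\]
Moreover,
\begin{equation}\label{two}
\EE(u,\psi\eta^p)=\frac12\iint_{A_n\times A_n}KJ(\delta u)\,\delta(\psi\eta^p)\,dx\,dy+\int_{A_n}\psi\eta^p\int_{\R^N\setminus A_n}KJ(\delta u)\,dy\,dx .
\end{equation}

\emph{The second term.} Let $x\in A_n$ with $\eta(x)>0$, so that $0\le u(x)\le h$. There are three kinds of points $y\notin A_n$.
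\begin{itemize}
\item Those outside $B_2$ contribute at most $\gamma P$ to the inner integral.
\item Those in $B_2$ with $e(y)\ge k_n$ satisfy $u(y)-u(x)\ge(u(y)-h)_+$. Since $(u-h)_+$ vanishes on the rest of $B_2$, they contribute at most $-g$.
\item Each remaining point lies in $A_i\setminus B_{r_{i+1}}$ for some $i<n$, and then $|x-y|\ge2^{-i-3}$. These points contribute at most
\[
\gamma h^{p-1}\sum_{i<n}2^{i(N+sp)}M_i\le\gamma P .
\]
\end{itemize}
So the inner integral is at most $\gamma_1P-g$, and this fixes $\gamma_1$. The second term of \eqref{two} is therefore at most $(2\gamma_1P-g)\int z^2\eta^p$. On the other hand, $\int\partial_t\Phi\,\eta^p\le(g-2\gamma_1P)\int z^2\eta^p$. The sum of the two is nonpositive.

\emph{The first term.} Let $x,y\in A_n$ with $e(x)\le e(y)$. Then $z(x)\ge z(y)$ and $u(x)\le u(y)$. The quantity $J(\delta u)\delta(\psi\eta^p)$ is nonpositive unless $\eta(y)>\eta(x)$. In that case it is at most
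\[
z^2(y)\,\big(|\delta u|\eta(y)\big)^{p-1}\Big(2p|\delta\eta|-\frac{|\delta u|\eta(y)}h\Big)\le\gamma h^{p-1}|\delta\eta|^p .
\]
The first term of \eqref{two} is thus at most
\[
\gamma P2^{np}\iint_{A_n\times A_n}|x-y|^{p-sp-N}dx\,dy\le\gamma P2^{np}M_n^{1+\beta}.
\]

Under either hypothesis, $\int\Phi\eta^p\to0$ as $t\downarrow t_o$. Since $z\ge2^{-n-1}$ on $A_{n+1}$, integration in time gives
\[
M_{n+1}\le\gamma|I|P\,2^{(p+3)n}M_n^{1+\beta}\le\frac\gamma{\gamma_*}\,b^{-n}.
\]
For large $\gamma_*$ this is at most $|B_2|b^{-n-1}$.
\end{proof}

The second lemma transfers positivity from a small ball to the unit scale. The factor $r^{N-sp}$ in its hypothesis is comparable to the capacity of $B_r$.

\begin{lemma}\label{transfer}
Let $sp<N$ and $\lambda>0$. There are $R_*\ge4$, $S>1$ and $\eps_o\in(0,\frac14)$, depending only on the data, with the following property. Suppose that $\phi(a)=a$ on $[0,H]$, that $e\ge0$ in $B_{R_*}\times(-1,0)$, and that
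\[
\sup_{-1<t<0}\int_{|y|>R_*}\frac{u_-^{p-1}}{|y|^{N+sp}}\,dy\le\eps_o .
\]
If $r\le1$, $H^{p-1}r^{N-sp}\ge S$, and $u\ge H$ on at least half of $B_r\times(-1,-\frac12)$, then $e\ge\eps_o$ a.e.\ in $B_1\times(-\eps_o,0)$.
\end{lemma}

\begin{proof}
Put $\bar q=\max\{1,p-1\}$, $q'=(1+\eps)(p-1)$ and $q=\max\{1,q'\}$. Since $\lambda>0$, we can fix $\eps$ so small that $q'<1$ if $p<2$, and
\begin{equation}\label{exp}
\vartheta:=p-1+\frac{sp}N-q>\frac{sp}N(q-\bar q).
\end{equation}
A level $k_o\ge4$ will be fixed in Step 2. We require $S\ge k_o^{p-1}$, so that $H\ge k_o$. Assume that the conclusion fails.

\emph{Step 1.} We claim that, if $\eps_o$ is small in terms of $k_o$, then
\begin{equation}\label{start}
\int_{-1}^{-1/4}\!\int_{B_2}(1+u_{k_o})^{\bar q}\,dx\,dt\le\gamma,\qquad\text{with $\gamma$ independent of }k_o .
\end{equation}
Let $p\ge2$. In Lemma~\ref{heat} take $\rho=R_*/2$, $I=(-1,0)$, $t_1=-\frac14$, $m=1$ and $h=4$. Then \eqref{H1} holds if $R_*$ is large and $\eps_o$ is small. So \eqref{H2} must fail, which gives \eqref{start}.

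Let $p<2$, and suppose that $\int_{B_3}u_{k_o}\,dx\ge1$ for a.e.\ $t\in(-\tau,-\tau/2)$, where $\tau\le\frac14$. Since $u^{p-1}\ge k_o^{p-2}u_{k_o}$, condition \eqref{H2} holds with $\rho=2$, $I=(-\tau,0)$, $t_1=-\tau/2$ and $m=ck_o^{p-2}\tau$. With $h=4m$, condition \eqref{H1} holds if $\tau$ and $\eps_o$ are small in terms of $k_o$. For $\eps_o\le\min\{m,\tau/2\}$, Lemma~\ref{heat} would then give the conclusion.

Hence \eqref{E} is available, with $k=k_o$, at some $t_*>-\frac14$ for which $\int_{B_3}u_{k_o}(\cdot,t_*)\,dx\le1$. The bounded function $X(\rho)=\sup_{t<t_*}\int_{B_\rho}(1+u_{k_o})\,dx$ then satisfies
\[
X(\rho)\le\gamma+\frac{\gamma X(\rho')^{q'}}{(\rho'-\rho)^p}\le\frac12X(\rho')+\frac\gamma{(\rho'-\rho)^{p/(1-q')}},\qquad2\le\rho<\rho'\le3 .
\]
The usual iteration in $\rho$ gives $X(2)\le\gamma$, and \eqref{start} follows.

\emph{Step 2.} Let $k_n=2^nk_o$ and
\[
D_n=B_{\frac32+\frac1{2(n+1)}}\times\Big(-1,-\frac38+\frac1{8(n+1)}\Big),\qquad Y_n=\iint_{D_n}(1+u_{k_n})^q\,dx\,dt .
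\]
By \eqref{start}, $Y_0\le M:=\gamma k_o^{q-\bar q}$. Suppose $k_n\le H$. Use \eqref{E} with $k=k_n$ and the radii of $D_{n+1}$ and $D_n$, and average over $t_*$ between the top times of these two cylinders. Both terms on the left of \eqref{E}, taken over $D_{n+1}$, are then at most $\gamma(n+1)^{2p}Y_n$. Therefore
\[
|\{u\ge k_n\}\cap D_{n+1}|\le k_n^{1-p-\frac{sp}N}\big(\gamma(n+1)^{2p}Y_n\big)^{1+\frac{sp}N},
\]
and
\[
Y_{n+1}\le Y_n+(3k_n)^q|\{u\ge k_n\}\cap D_{n+1}|\le Y_n+\gamma(n+1)^{4p}2^{-n\vartheta}k_o^{-\vartheta}Y_n^{1+\frac{sp}N}.
\]
By \eqref{exp} we can fix $k_o$, in terms of the data, so that $k_o^{-\vartheta}M^{sp/N}$ is as small as we wish. Induction then gives $Y_{n+1}\le2M$ whenever $k_n\le H$. Taking the largest such $n$, we get
\[
\int_{-1}^{-3/8}\!\int_{B_{3/2}}(1+u_H)^q\,dx\,dt\le2M .
\]

\emph{Step 3.} Apply \eqref{E} once more, with $k=H$, radii $1$ and $\frac32$, and averaged over $t_*\in(-\frac12,-\frac38)$. This gives
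\[
cH^{p-1}r^{N-sp}\le H^{p-1}\int_{-1}^{-1/2}|\{u(\cdot,t)\ge H\}\cap B_r|^{1-\frac{sp}N}dt\le\gamma M,
\]
which is a contradiction if $S$ is large.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S:T1}

Let $\II=[e^-,e^+]$. We call the triple $(R,\omega,\II)$ \emph{admissible} if, with $Q=Q_R(\omega^{2-p})$,
\[
e\in\II\ \text{ a.e.\ in }Q,\qquad|\phi(\II)|\le\omega,\qquad\Tail\big(\dist(u,\phi(\II));Q\big)\le\omega .
\]
Rescaling reduces an admissible triple to one with $R=\omega=1$.

\begin{lemma}\label{restart}
Let $(1,1,\II)$ be admissible and $\rho\le1$. Suppose $e\in\II'\subset\II$ a.e.\ in $Q_\rho$, and $|\phi(\II')|\le\omega'$ for some $\omega'\in[\frac12,1]$. Then $(c\rho,\omega',\II')$ is admissible.
\end{lemma}

\begin{proof}
For small $c$ the new cylinder lies in $Q_\rho$. At the relevant times, $\dist(u,\phi(\II'))$ vanishes in $B_\rho$ and is at most $1+\dist(u,\phi(\II))$ elsewhere. Hence the $(p-1)$-th power of the new tail is at most $\gamma c^{sp}\le2^{1-p}$.
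\end{proof}

Rescale the reference cylinder to $Q_1$, with $\omega=1$, and let $\II_0=[\inf_{Q_1}e,\sup_{Q_1}e]$. The same computation shows that $(c,1,\II_0)$ is admissible.

\subsection{The First Step}
\begin{lemma}\label{step}
There are $h_o,\rho_o\in(0,\frac14)$, depending only on the data, with the following property. Let $(1,1,\II)$ be admissible with $|\phi(\II)|\ge\frac12$. Let $m\in(0,1]$ be such that $\phi$ increases by at most $h_o$ on each subinterval of $\II$ of length at most $4m$. Then either $e\ge e^-+m$ or $e\le e^+-m$ holds a.e.\ in $Q_{\rho_om^{1/(sp)}}$.
\end{lemma}

\begin{proof}
Put $\tau=\gamma_2m\rho_o^{sp}$. One of $u-\phi(e^-)$ and $\phi(e^+)-u$ is at least $\frac14$ on half of $B_{2\rho_o}\times(-\tau,-\tau/2)$. By symmetry, let it be the first. We use Lemma~\ref{heat} with $\rho=\rho_o$, $I=(-\tau,0)$, $t_1=-\tau/2$, $e_o=e^-$ and $h=h_o$. Condition \eqref{H2} holds if $\gamma_2\ge2$ is large. The left side of \eqref{H1} is at most $\gamma_2m(h_o^{p-1}+\rho_o^{sp})$. So \eqref{H1} holds, and $\tau\le1$, if $h_o$ and $\rho_o$ are small.
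\end{proof}

\subsection{The Induction}\label{S:ind}
We construct admissible triples $(R_j,\omega_j,\II_j)$, starting from $(c,1,\II_0)$. At each step we rescale and use Lemma~\ref{restart}.
\begin{itemize}
\item If $|\phi(\II_j)|<\omega_j/2$, we take $\II_{j+1}=\II_j$, $\omega_{j+1}=\omega_j/2$ and $R_{j+1}=cR_j$.
\item Otherwise Lemma~\ref{step} gives $\II_{j+1}\subset\II_j$ with $|\II_{j+1}|=|\II_j|-m_j\omega_j$. We take $\omega_{j+1}=\omega_j$ and $R_{j+1}=cm_j^{1/(sp)}R_j$.
\end{itemize}
Here $m_j>0$ depends only on the data, on $\omega_j$, and on the modulus of continuity of $\phi$ in $\II_0$. For each value of $\omega_j$, the second case occurs at most $|\II_0|/(m_j\omega_j)$ times. Hence $\omega_j\to0$, at a rate that is locally uniform in the vertex, and $u$ is continuous.

If $\phi$ is $1$-Lipschitz, we take $m_j=m_o:=h_o/4$. Summing over the two cases gives
\[
\sum_j\omega_j\le2+|\II_0|/m_o .
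\]
Since $\omega_j^{2-p}\ge\omega_j\ge2^{-j}$, the $j$-th cylinder contains $Q_{c^{j+1}}$ for a suitable $c$. This proves \eqref{dini}. \qed

\medskip
The argument also shows the following. If $\phi$ is $1$-Lipschitz and $(1,1,\II)$ is admissible, then
\begin{equation}\label{half}
\osc_{Q_\rho}u\le\tfrac12\qquad\text{for some $\rho$ with }\log(1/\rho)\le\gamma(1+|\II|).
\end{equation}

\section{Proof of Theorem~\ref{T2}}

\begin{proposition}\label{main}
Let $sp<N$, let $\phi=\phi_\Lambda$, and let $(1,1,\II)$ be admissible. Then
\[
\osc_{Q_\rho}u\le1-c\qquad\text{for some $\rho$ with }\log(1/\rho)\le\gamma(1+\Lambda)^{1/\sigma}.
\]
\end{proposition}

Since $|\II|\le1+\Lambda$, the case $\sigma=1$ follows from \eqref{half}. In the next three subsections we assume $\lambda>0$.

\subsection{Reduction to One Phase}
We may assume $|\phi(\II)|\ge\frac12$. By Lemma~\ref{step} and the symmetry $(e,u)\mapsto(\Lambda-e,-u)$, we may assume $e\ge e^-+m_o$ in $Q_c$. If $\phi(e^-+m_o)=\phi(e^-)+m_o$, we are done. Otherwise $-m_o<e^-<\Lambda$, and hence $0<e\le\Lambda+1$ in $Q_c$. Use Lemma~\ref{restart}, rescale, and subtract $\Lambda$ from $e$. We are left with the situation
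\[
-\Lambda\le e\le1\ \text{ and }\ u=e_+\ \text{ in }Q_1,\qquad\Tail\big(\dist(u,[0,1]);Q_1\big)\le1 .
\]

Let $R_*,S,\eps_o$ be as in Lemma~\ref{transfer}. Fix $\theta\in(0,1/R_*]$ with $\theta^{sp}\le\eps_o$. With small constants $c_1,c_2$ to be chosen in terms of the data, put
\[
d=c_1(1+\Lambda)^{-1/\sigma},\qquad\ell_j=\theta^j(c_2d^{p-1})^{\frac1{sp}},\qquad t_j=d^{2-p}\ell_j^{sp},\qquad r_j=\varrho\,\ell_j,
\]
where $\varrho$ is defined by $(4d)^{1-p}(2\varrho)^{N-sp}=S$. Then
\[
\Theta:=\frac{t_j}{r_j^{sp}}=c\,d^{1-\sigma},\qquad t_0=c_2d .
\]
For small $c_1$ and $c_2$, we have $2\varrho\le1$, $R_*\ell_0\le1$, $t_0\le1/(8\gamma_*)$, and $\Theta$ is as large as we wish.

Call the index $j$ \emph{hot} if $u\ge\frac12$ on at least half of $B_{2r_j}\times(-t_j,-t_j/2)$, and \emph{cold} otherwise. We follow two bounds, on cylinders of different shapes:
\begin{equation}\label{ab}
e\le a_j\ \text{ in }B_{R_*\ell_j}\times(-t_j,0),\qquad e\ge b_j\ \text{ in }B_{2r_j}\times(-t_j,0).
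\end{equation}
They start from $a_0=1$ and $b_0=-\Lambda$. Cold indices will lower $a_j$, and hot indices will raise $b_j$. A bound that is not improved is kept, since the cylinders are nested. We stop as soon as $a_j<\frac34$ or $b_j>-1$.

\subsection{The First Alternative}
Let $j$ be cold. We show that one can take $a_{j+1}=a_j-\eps_1d$, with $\eps_1\in(0,\eps_o]$ depending only on the data. Consider
\[
(\tilde e,\tilde u)(x,t)=d^{-1}(a_j-e,\ a_j-u)(\ell_jx,t_jt).
\]
This is a solution with $\tilde e\ge0$ in $B_{R_*}\times(-1,0)$. Since $a_j\ge\frac34$, its nonlinearity is the identity on $[0,H]$, where $H=1/(4d)$. Moreover $\tilde u\ge H$ on half of $B_{2\varrho}\times(-1,-\frac12)$, and $H^{p-1}(2\varrho)^{N-sp}=S$.

It remains to check the tail. For $-t_j<t<0$ and $i<j$, we have $(u-a_j)_+\le(j-i)\eps_1d$ in $B_{R_*\ell_i}$. Everywhere we have $(u-a_j)_+\le j\eps_1d+\dist(u,[0,1])$. Summing over annuli gives
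\[
\int_{|y|>R_*}\frac{\tilde u_-^{p-1}}{|y|^{N+sp}}\,dy\le\gamma\eps_1^{p-1}\sum_{i\ge1}i^{p-1}\theta^{(i-1)sp}+\gamma d^{1-p}\ell_0^{sp}\le\gamma\eps_1^{p-1}+\gamma c_2 .
\]
This is at most $\eps_o$ if $\eps_1$ and $c_2$ are small. Lemma~\ref{transfer} yields $e\le a_j-\eps_od$ in $B_{\ell_j}\times(-\eps_ot_j,0)$, which contains the next cylinder in \eqref{ab}.

Hence at most $\gamma/d$ cold indices occur before we stop.

\subsection{The Second Alternative}
Let $j$ be hot. We use Lemma~\ref{heat} with $\rho=r_j$, $I=(-t_j,0)$, $t_1=-t_j/2$, $e_o=b_j$ and
\[
m=\min\{c\Theta,|b_j|/4\}\ge\tfrac14 .
\]
The left side of \eqref{H2} is at least a constant times $\Theta$, so \eqref{H2} holds for small $c$. Since $\phi=0$ on $[b_j,b_j+4m]$, we may take $h$ arbitrarily small. Also $u\ge0$ in $Q_1$, so the tail contributes at most $t_j\le1/(8\gamma_*)$ to \eqref{H1}. Thus \eqref{H1} holds, and we can take $b_{j+1}=b_j+m$.

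The number of hot indices before we stop is therefore at most
\[
\gamma\frac\Lambda\Theta+\gamma\log(2+\Lambda)\le\frac\gamma d .
\]

So we stop at some $j\le\gamma/d$. Both cylinders in \eqref{ab} contain $Q_{r_j}$, and $\log(1/r_j)\le\gamma/d$. If $a_j<\frac34$, then $\osc_{Q_{r_j}}u\le\frac34$. If $b_j>-1$, then $(cr_j,1,[-1,1])$ is admissible, and \eqref{half} gives $\osc u\le\frac12$ in $Q_{cr_j}$, with a smaller $c$. Proposition~\ref{main} is proved.

\subsection{The Induction}\label{S:ind2}
Rescale so that $R=\omega=1$. Proposition~\ref{main} and Lemma~\ref{restart} produce admissible triples $(R_j,\omega_j,\II_j)$ with
\[
R_0=c,\qquad\omega_j=(1-c)^j,\qquad\log\frac{R_j}{R_{j+1}}\le\gamma\Big(1+\frac L{\omega_j}\Big)^{1/\sigma}.
\]
The $j$-th cylinder contains $Q_{\bar R_j}$, where $\bar R_j=R_j\omega_j^{1/(sp)}$. Estimate \eqref{mod} is trivial for $r>\bar R_0$. If $\bar R_{j+1}<r\le\bar R_j$, then $\osc_{Q_r}u\le\omega_j$, and summing the geometric series gives
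\[
\log\frac2r\le\gamma(j+1)+\gamma\Big(\frac L{\omega_j}\Big)^{1/\sigma}.
\]
If the first term on the right is the larger one, then $\omega_j\le\gamma r^\alpha$. Otherwise $\omega_j\le\gamma L(\log\frac2r)^{-\sigma}$. \qed

\section{Proof of Theorem~\ref{T3}}\label{S:ex}

Let $n$ be large. Put $d=1/(4n)$ and
\[
\Sigma=\sum_{i\ge0,\ 2^id\le1}(2^id)^{-\lambda/N},\qquad\Theta=\gamma_3\,\Sigma^{\frac N{N-sp}},\qquad L=n\Theta,
\]
with a large constant $\gamma_3$. Since $\Sigma\ge c$, the number $\Theta$ is large. We have $L\le\gamma n^\sigma$ if $\lambda\ne0$, and $L\le\gamma n(\log n)^{N/(N-sp)}$ if $\lambda=0$.

\subsection{The Construction}
Let $R_j=2^{-j}$. Choose times $t_1<\dots<t_{n+1}=0$ with
\[
\tau_j:=t_{j+1}-t_j=2^{-sp-2}\gamma_*^{-1}\Theta R_j^{sp}.
\]
For large $\gamma_3$ we have $t_1<-1$. We construct $v=1-u$, vanishing outside $B_2$, in $n$ stages. Start from a Lipschitz function $v(t_1)$ with $0\le v(t_1)\le1$ and $v(t_1)=1$ on $B_{R_1}$.

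Suppose $v(t_j)=1$ on $B_{R_j}$. On $[t_j,t_{j+1}]$, let $(v,\chi_j)$ be given by Lemma~\ref{exist} with initial values $v(t_j)$ and $\chi_j(t_j)=\Theta\one_{B_{R_j}}$. The pair $(v+\chi_j,v)$ solves \eqref{eq} with $\phi(a)=\min\{a,1\}$. Apply the second part of Lemma~\ref{heat} with $e_o=0$, $4m=1+\Theta$, $h=1$ and $\rho=R_{j+1}$. Condition \eqref{H1} holds by the choice of $\tau_j$. Since $m\ge1$, we obtain
\begin{equation}\label{core}
v=1\quad\text{in }B_{R_{j+1}}\times[t_j,t_{j+1}],
\end{equation}
and the next stage can begin.

To join the stages, define for $t\in[t_j,t_{j+1}]$
\[
X(t)=\chi_j(t)-\chi_j(t_{j+1})+\sum_{i>j}\big(\chi_i(t_i)-\chi_i(t_{i+1})\big).
\]
This is the latent heat that will still be absorbed after time $t$. It is continuous in time with values in $L^1$, and $0\le X\le L$. Also $\partial_tX=\partial_t\chi_j$ during stage $j$. If $X(x,t)>0$, then $\chi_j(x,t)>0$ or $x\in B_{R_{j+1}}$, and in both cases $v(x,t)=1$. Hence
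\[
u=1-v,\qquad e=L+u-X
\]
is a weak solution in $B_2\times(t_1,0]$ with $\phi=\phi_L$.

\subsection{The Water Stays Warm}
Put $F_j=\Theta|B_{R_j}|$. We claim that
\begin{equation}\label{mass}
\int\big(v(t_j)-(j-1)d\big)_+dx\le2^{N+1}F_j,\qquad1\le j\le n+1 .
\end{equation}
For $j=1$ this holds because $\Theta\ge2^N$. Assume it for some $j\le n$, and let $a=(j-1)d$. Use \eqref{B} with $\psi(v)=\min\{1,(v-a)_+/k\}$. By the Sobolev inequality \cite[Theorem 6.5]{DPV},
\[
\EE(v,\psi(v))\ge ck^{p-1}[\psi(v)]_{\R^N}^p\ge ck^{p-1}|\{v\ge a+k\}|^{1-\frac{sp}N}.
\]
Therefore
\[
\int_{t_j}^{t_{j+1}}\big(k\,|\{v(t)\ge a+k\}|\big)^{1-\frac{sp}N}dt\le\gamma F_jk^{-\lambda/N}.
\]
Now $(v-a-d)_+\le\sum_kk\,\one_{\{v\ge a+k\}}$, where $k$ runs over the numbers $2^id\le1$. Summing over these $k$ gives
\[
\int_{t_j}^{t_{j+1}}\Big(\int(v-a-d)_+dx\Big)^{1-\frac{sp}N}dt\le\gamma F_j\Sigma\le\tau_jF_j^{1-\frac{sp}N}.
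\]
The last inequality holds for large $\gamma_3$, because $\tau_jF_j^{-sp/N}=c\,\Theta^{1-sp/N}$. So $\int(v-a-d)_+dx\le F_j$ at some time in stage $j$. Apply \eqref{B} from that time on, with $\psi(v)$ increasing to $\one_{\{v>a+d\}}$. At time $t_{j+1}$ the same integral is then at most $2F_j=2^{N+1}F_{j+1}$. This proves \eqref{mass}.

At time $0$, \eqref{mass} gives $|\{v>\frac12\}|\le8F_n$, while $v=1$ on $B_{R_{n+1}}$ by \eqref{core}. Since $v$ is continuous in time with values in $L^2$, it follows that
\[
\osc_{Q_\rho}u\ge\tfrac12\qquad\text{whenever }\gamma\Theta^{1/N}2^{-n}\le\rho\le1 .
\]

Finally let $\rho_1^{sp}=1/(2L)$. The pair $L^{-1}(e,u)(\rho_1x,L^{2-p}\rho_1^{sp}t)$ is a solution in $B_2\times(-2,0]$ with latent heat $1$. The numbers $\Theta$ and $L$ grow polynomially in $n$. So, for large $n$, the temperature of this solution oscillates by at least $1/(2L)$ on $Q_{2^{-n/2}}$. Given $r$, we take $n=\lceil2\log_2(1/r)\rceil$. \qed

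\section{Proof of Theorem~\ref{T4}}

Let $0\le u\le1$ in $B_4\times(-1,0)$, with latent heat at most $\Lambda$, where $\Lambda\ge1$. After this normalization the melting temperature is arbitrary, and by symmetry we assume that it is at most $\frac12$. We show that
\begin{equation}\label{gain}
\osc_{B_c\times(-c^2,0)}u\le1-c\Lambda^{-\frac{N-2}2}.
\end{equation}
Put
\[
V(k,r,t)=|\{u(\cdot,t)<k\}\cap B_r|,\qquad Z(k,r,I)=\sup_IV+\int_IV^{1-\frac2N}dt .
\]
Note that $\int_IV\,dt\le Z^{1+2/N}$. Use \eqref{chain} with $\psi(u)=(k-u)_+$. The primitive $\int_e^\infty(k-\phi(a))_+da$ lies between $\frac12(k-u)_+^2$ and $\frac12(k-u)_+^2+\Lambda\one_{\{u<k\}}$. Together with the Sobolev inequality, this gives
\begin{equation}\label{Z}
Z(k',r',I)\le\frac\gamma{(k-k')^2}\Big(\Lambda V(k,r,t_1)+\frac1{(r-r')^2}\int_IV(k,r,t)\,dt\Big)
\end{equation}
for $\frac12\le k'<k\le\frac34$, $1\le r'<r\le2$, a.e.\ $t_1$, and $I=(t_1,t_2)$.

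\emph{Step 1.} Suppose $u(\cdot,t_1)\ge\frac58$ in $B_{3/2}$. Let $Z_n=Z(\frac12+2^{-n-3},1+2^{-n-1},I)$. By \eqref{Z}, $Z_1\le\gamma|I|$ and $Z_{n+1}\le\gamma16^nZ_n^{1+2/N}$. So there is $\tau\in(0,\frac12)$, depending only on the data, such that $u\ge\frac12$ in $B_1\times I$ whenever $|I|\le\tau$.

\emph{Step 2.} Now let
\[
I_n=\big(-\tfrac34\tau-2^{-n-2}\tau,-\tfrac12\tau\big),\qquad Z_n=Z\big(\tfrac58+2^{-n-3},\tfrac32+2^{-n-1},I_n\big).
\]
In \eqref{Z}, choose $t_1\in I_n\setminus I_{n+1}$ with $V^{1-2/N}\le\gamma2^nZ_n$ at that time. Then
\[
Z_{n+1}\le\gamma^{n+1}Z_n\Big(\Lambda Z_n^{\frac2{N-2}}+Z_n^{\frac2N}\Big).
\]
Hence $Z_n\to0$ if $Z_0\le c\Lambda^{-(N-2)/2}$. In that case $u\ge\frac58$ in $B_{3/2}\times(-\frac34\tau,-\frac12\tau)$, and Step 1 gives $u\ge\frac12$ in $B_1\times(-\frac12\tau,0)$.

\emph{Step 3.} By \eqref{chain}, $v=\min\{1-u,\frac14\}$ is a nonnegative supersolution of $\partial_tv-\operatorname{div}(ADv)=0$. Let $d=c_3\Lambda^{-(N-2)/2}$, with $c_3\le\frac14$. If $v\ge d$ in $B_1\times(-\frac18\tau,0)$, then \eqref{gain} holds. Otherwise the weak Harnack inequality \cite{Moser,Tru}, valid for exponents below $1+\frac2N$, gives
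\[
\int_{-\tau}^{-\tau/4}\!\int_{B_3}(v/d)^{1+\frac1N}dx\,dt\le\gamma .
\]
Apply the test function of Proposition~\ref{flux} to $(1-u)/d$, with $k=1/(4d)$ and $\eps=1/N$. Here the cutoff error is $\iint\psi^2|\psi'|^{-1}|D\eta|^2$, taken over $\{(1-u)/d<k\}$. So \eqref{E} holds with $s=1$ and $p=2$, on the time interval $(-\tau,t_*)$. Averaging over $t_*\in(-\frac12\tau,-\frac14\tau)$, we get $kZ_0\le\gamma$, that is, $Z_0\le\gamma d$. For small $c_3$, Step 2 applies and \eqref{gain} follows.

By \eqref{gain}, an oscillation $\omega$ is halved after at most $\gamma(1+L/\omega)^{(N-2)/2}$ dyadic scales. The computation of Section~\ref{S:ind2}, with $2/(N-2)$ in place of $\sigma$, completes the proof. \qed

\appendix
\section{Time Mollification}\label{A}

We prove \eqref{chain} by the convexity argument of \cite{AL}. By linearity we may assume that $\zeta\ge0$ and that $\psi$ is nondecreasing, so that $\Psi$ is convex. Let $g=\psi(u)\zeta$ and $g_h(t)=\frac1h\int_{t-h}^tg(\tau)\,d\tau$, for small $h$ of either sign. This function is bounded, has compact support and a bounded time derivative, and belongs to $L^p(0,T;W^{s,p}(\R^N))$. By mollification it may be used in the weak formulation, which gives
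\[
\int\EE(u,g_h)\,dt=-\iint\frac{e(t+h)-e(t)}h\,\psi(u(t))\,\zeta\,dx\,dt .
\]
By convexity, $(e(t+h)-e(t))\psi(u(t))\le\Psi(e(t+h))-\Psi(e(t))$. So, for $h>0$,
\[
\int\EE(u,g_h)\,dt\ge\iint\Psi(e)\,\frac{\zeta(t)-\zeta(t-h)}h\,dx\,dt,
\]
and the opposite inequality holds for $h<0$. Since $g_h\to g$ in $L^p(0,T;W^{s,p}(\R^N))$, letting $h\to0$ from both sides proves \eqref{chain}. The same proof applies to \eqref{loc}.

\section{Existence for the One-Phase Problem}

Let $K=|x-y|^{-N-sp}$, and let $W$ be the space of functions in $W^{s,p}(\R^N)\cap L^2(\R^N)$ that vanish outside $B_2$.

\begin{lemma}\label{exist}
Let $v_o\in W$ and $\chi_o\in L^\infty(B_2)$ satisfy
\[
0\le v_o\le1,\qquad0\le\chi_o\le\Theta,\qquad\chi_o(1-v_o)=0 .
\]
On any bounded time interval there are $v\in C_tL^2$ and $\chi\in C_tL^1$ with these initial values. They satisfy the same three conditions, $v(t)$ is bounded in $W$, $\chi$ is nonincreasing in time, and
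\[
\partial_t(v+\chi)+\LL v=0\quad\text{weakly in }B_2 .
\]
Moreover, let $\psi:[0,1]\to[0,1]$ be Lipschitz and nondecreasing with $\psi(0)=0$, and put $G(a)=\int_0^a\psi$. Then, for $t'<t$,
\begin{equation}\label{B}
\int G(v(t))\,dx+\int_{t'}^t\EE(v,\psi(v))\,d\tau\le\int G(v(t'))\,dx+\int\chi_o\,dx .
\end{equation}
\end{lemma}

\begin{proof}
We discretize time with step $h$, starting from $(v^0,\chi^0)=(v_o,\chi_o)$. Put $\mathcal F(v)=\frac1p\EE(v,v)$, and let $v^i$ minimize
\[
\mathcal F(v)+\frac1h\int_{B_2}\Big(\frac12v^2+\Theta(v-1)_+-(v^{i-1}+\chi^{i-1})v\Big)dx
\]
over $W$. Truncation shows that $0\le v^i\le1$. The Euler--Lagrange equation provides $\chi^i$ with $0\le\chi^i\le\Theta$, $\chi^i(1-v^i)=0$, and
\[
v^i+\chi^i-v^{i-1}-\chi^{i-1}+h\LL v^i=0 .
\]
Test this with $v^i-v^{i-1}$. Since $(\chi^i-\chi^{i-1})(v^i-v^{i-1})\ge0$, we get
\[
\mathcal F(v^i)+h^{-1}\|v^i-v^{i-1}\|_2^2\le\mathcal F(v^{i-1}).
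\]
So the linear interpolants of $v^i$ are bounded in $L^\infty_tW\cap H^1_tL^2$. Along a subsequence they converge in $C_tL^2$, and those of $\chi^i$ converge weakly-$*$. The fluxes $J(\delta v^i)$ pass to the limit by a.e.\ convergence and the energy bound. The limit solves the equation against test functions with values in $W$, and $\chi$ is weakly continuous in time.

Apply Proposition~\ref{entropy} to $(e,u)=(1-v-\chi,1-v)$ with $\kappa<0$. Its right-hand side is nonpositive, because $u\ge0$ everywhere and $u=0$ on $\{e<\kappa\}$. Letting $\kappa\uparrow0$ shows that $\chi=e_-$ is nonincreasing. Being weakly continuous, it is then continuous in $L^1$.

Finally $\psi(v)\in W$, so the proof of \eqref{chain} applies without a spatial cutoff. It gives
\[
\frac d{dt}\int\big(G(v)+\psi(1)\chi\big)dx=-\EE(v,\psi(v)),
\]
and \eqref{B} follows.
\end{proof}

\end{document}
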